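\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{u^\dagger}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Hyperparameter Learning in Nonlinear Bayesian Inversion:\\ Adaptation and Coverage without Rescaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

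\begin{document}
\maketitle

\begin{abstract}
Gaussian priors with hyperparameters learnt from the data are a standard choice in Bayesian inversion. In linear problems they are known to adapt to the regularity of the unknown. In nonlinear problems most contraction theorems instead use a prior that is tuned to a known regularity and shrunk as the noise decreases. We show that, for a class of nonlinear problems, neither tuning nor shrinkage is needed. The class contains Darcy flow and the Schr\"odinger equation with lognormal coefficients, and data assimilation for the two-dimensional Navier--Stokes equations. With a sufficiently smooth Whittle--Mat\'ern prior and a fixed hyperprior, the hierarchical and empirical Bayesian posteriors recover the PDE solution at the minimax rate, adaptively and without logarithmic loss. In the last two problems the same holds for the state. There, for self-similar truths, the regularity is also recovered, and credible balls inflated by a constant are confidence sets of optimal size. The key hypothesis is that distant states approach the true data at most polynomially fast. We show that the resulting smoothness threshold is sharp up to an additive constant: below it the posterior can leave every bounded set, although the forward map is injective and locally stable. We also show that a fixed modification of the tails of the prior removes the need for this hypothesis.
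\end{abstract}

\noindent\textbf{Key words.} Bayesian inverse problems, nonlinear inverse problems, hierarchical Bayes, empirical Bayes, adaptation, credible sets.

\noindent\textbf{AMS subject classifications.} 62G05, 62G15, 62G20, 62C10, 35R30.

\section{Introduction}
A state $u$ in a separable Hilbert space $X$ is to be inferred from the data
\begin{equation}\label{eq:data}
y=G(u)+\gamma\eta ,
\end{equation}
where $G$ is a nonlinear map into a separable Hilbert space $Y$, $\eta$ is Gaussian white noise on $Y$, and $\gamma>0$ is small. Typically $u$ is the logarithm of a coefficient in a PDE, or an initial condition, and $G(u)$ is the solution. In the hierarchical approach $u$ is given a Gaussian prior $N(0,C(\theta))$, and the hyperparameters $\theta$ are either given a prior of their own or estimated from the marginal likelihood.

Dunlop, Helin and Stuart \cite{DHS} distinguish two reasons for learning $\theta$. It may be of interest in itself, or it may improve the inference about $u$. They prove consistency results for $\theta$ in diagonal linear problems, and they propose the non-diagonal and nonlinear cases for further study. This paper concerns the second reason, in the nonlinear case. Given data from a fixed function $\ud$ of unknown regularity, does the hierarchical method recover $\ud$ as well as any method that knows the regularity? Can its credible sets be trusted?

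The obstacle is global. Continuity and stability estimates for $G$ hold on bounded sets, with constants that often grow exponentially in the radius. A fixed Gaussian prior gives the complement of any bounded set a mass that does not depend on $\gamma$, while the states near $\ud$ that fit the data have exponentially small mass. A distant state that happens to fit the data can therefore take over the posterior. We give a condition that excludes this, show that it is close to necessary, and verify it for three standard PDE models.

\subsection{Literature Review}
For diagonal linear problems, Knapik, Szab\'o, van der Vaart and van Zanten \cite{KSVZ} proved that learning the regularity of a Gaussian prior gives the minimax rate up to logarithms. Szab\'o, van der Vaart and van Zanten \cite{SVZ} proved that the resulting credible balls, once inflated, cover truths satisfying a polished tail condition. Rousseau and Szab\'o \cite{RS17,RS20} developed general methods for both questions. Non-diagonal linear problems are treated in \cite{GVY,JPG}.

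The function space formulation of nonlinear problems, with a fixed Gaussian prior, is set out in \cite{Stu}. Vollmer \cite{Vol} proved consistency for an elliptic problem with priors of bounded support. Monard, Nickl and Paternain \cite{MNP} introduced the now standard device of multiplying a Gaussian prior by a power of the noise level. This confines the posterior to a bounded set, and they explain that without it the growth of the stability constant would defeat their proof. The device underlies the general theory in \cite{Nic} and the results for Darcy flow and Navier--Stokes in \cite{GN,NT,KN}. The power depends on the regularity assumed for the truth.

The results closest to ours are the following. Giordano and Nickl \cite{GN} also study a randomly truncated Gaussian series for Darcy flow. It needs no rescaling, adapts up to a logarithm in the forward problem, and gives an algebraic rate for very smooth conductivities. Their link function makes all constants grow polynomially, which excludes the lognormal model. Koers, Szab\'o and van der Vaart \cite{KSV} obtain adaptation and coverage by placing the prior on a transformed unknown for which the problem is linear. Abraham and Deo \cite{AD} adapt to compositional structure with a specially constructed deep Gaussian prior, and Wang \cite{Wang} analyses non-Bayesian estimators through generalized stability estimates. Hierarchical inference of smoothness for Navier--Stokes is studied computationally in \cite{SKC}. We know of no earlier adaptation or coverage theorem in these problems for a hierarchical Whittle--Mat\'ern prior on the unknown itself.

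Several ingredients of our proofs are borrowed. The framework of tests and prior mass is that of \cite{GV,VZ}. Excluding hyperparameters through upper bounds on prior mass is the method of \cite{RS17}, and our coverage argument follows the strategy of \cite{Cas,RS20}. Local PDE estimates in negative norms appear in \cite{NVW,KN}, and the maximum principle and energy arguments for Darcy flow have antecedents in \cite{Ric,BCDPW}.

\subsection{Our Contribution}
The main results are these.
\begin{itemize}
\item We prove that hierarchical and empirical Bayesian posteriors, built from a prior that does not depend on $\gamma$, adapt at the minimax rate in nonlinear problems (Theorem \ref{thm:main}).
\item For self-similar truths, in problems with a two-sided local estimate, we prove that the regularity is recovered and that inflated credible balls are adaptive confidence sets (Theorem \ref{thm:cover}).
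\item We identify how smooth a Gaussian prior must be to exclude distant states, up to an additive constant (Proposition \ref{prop:fail}). A fixed change to the tails of the prior excludes them for every injective map that satisfies our local conditions.
\item We prove the required global estimates for lognormal Darcy flow, the lognormal Schr\"odinger equation and Navier--Stokes (Theorem \ref{thm:ex}). Their constants are polynomial in the norm of the competing state, despite the exponential link.
\end{itemize}

Section \ref{sec:BIP} defines the priors and the two posteriors. Section \ref{sec:theory} contains the general theory and Section \ref{sec:ex} the examples. Section \ref{sec:C} concludes, and the appendix holds the supporting lemmas.

\section{Bayesian Inverse Problems}\label{sec:BIP}
Section \ref{ssec:prior} describes the Gaussian priors. Sections \ref{ssec:HI} and \ref{ssec:EB} describe the two ways of learning their hyperparameters. We write $n=\gamma^{-2}$ throughout.

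\subsection{Gaussian Priors}\label{ssec:prior}
Fix an orthonormal basis $\{\varphi_j\}_{j\ge1}$ of $X$ and an integer $d\ge1$. With $u_j=\la u,\varphi_j\ra$, define
\[
\|u\|_t^2=\sum_{j\ge1}j^{2t/d}u_j^2,\qquad t\in\R .
\]
Let $\cH^t$ be the corresponding space, $B_t(R)$ its closed ball of radius $R$, and $P_J$ the projection onto the first $J$ basis vectors. The norm of $Y$ carries no subscript. In the examples the $\varphi_j$ are eigenfunctions of a Laplacian on a $d$-dimensional domain, and Weyl's law makes $\|\cdot\|_t$ a spectral Sobolev norm.

The hyperparameter $\theta=(\sigma,\ell,\nu)$ consists of an amplitude, a length-scale and a regularity. It ranges over a compact box $\Theta\subset(0,\infty)^3$, whose sides may be single points, and $\nu$ ranges over $[\nu_-,\nu_+]$. The prior $\mu_\theta=N(0,C(\theta))$ satisfies $C(\theta)\varphi_j=\tau_j(\theta)\varphi_j$, where
\begin{equation}\label{eq:eig}
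c\,j^{-1-2\nu/d}\le\tau_j(\theta)\le C\,j^{-1-2\nu/d}\qquad\text{for all }j\ge1,\ \theta\in\Theta .
\end{equation}
This holds for the Whittle--Mat\'ern covariance, a multiple of $\sigma^2\ell^d(I-\ell^2\Delta)^{-\nu-d/2}$. Each $\mu_\theta$ is concentrated on $\cH^\alpha$ for every $\alpha<\nu_-$.

\subsection{Hierarchical Inversion}\label{ssec:HI}
The negative log-likelihood is $\Phi(u;y)=n\big(\tfrac12\|G(u)\|^2-\la y,G(u)\ra\big)$. The hyperprior $\rho$ has a density $\rho_0$ on $\Theta$ that is bounded above and away from zero. The hierarchical posterior is
\begin{equation}\label{eq:post}
\Pi(\dee u,\dee\theta\,|\,y)\propto e^{-\Phi(u;y)}\,\pi(\dee u,\dee\theta),\qquad
\pi(\dee u,\dee\theta)=e^{-W(\|u\|_\alpha)}\mu_\theta(\dee u)\rho(\dee\theta).
\end{equation}
Our main interest is the conditionally Gaussian case $W=0$. We also allow a fixed $\alpha<\nu_-$ and a fixed nondecreasing function $W:[0,\infty)\to[0,\infty)$, which thins the tails of the prior.

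\subsection{Empirical Bayesian Estimation}\label{ssec:EB}
Let $Z_\theta=\int e^{-\Phi(u;y)-W(\|u\|_\alpha)}\mu_\theta(\dee u)$. Fix $\kappa>0$, and let $\Theta_n\subset\Theta$ be a grid of at most $n^\kappa$ points whose regularities come within $1/\log n$ of every point of $[\nu_-,\nu_+]$. Let $\hat\theta$ maximize $\rho_0(\theta)Z_\theta$ over $\Theta_n$. The empirical Bayesian posterior $\Pi_{\mathsf E}$ is the measure \eqref{eq:post} with $\rho$ replaced by the point mass at $\hat\theta$.

Let $\Pi'$ be the posterior \eqref{eq:post} with $\rho$ uniform on $\Theta_n$. Since $Z_{\hat\theta}\ge c\max_{\Theta_n}Z_\theta$, we have
\begin{equation}\label{eq:dom}
\Pi_{\mathsf E}(\cdot\,|\,y)\le Cn^\kappa\,\Pi'(\cdot\,|\,y).
\end{equation}
Exponentially small bounds for $\Pi'$ therefore carry over to $\Pi_{\mathsf E}$. Both the fixed hyperprior and the uniform one satisfy, for large $n$,
\begin{equation}\label{eq:hyper}
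\rho\big(|\nu-\beta|\le1/\log n\big)\ge n^{-\kappa}\qquad\text{for all }\beta\in[\nu_-,\nu_+].
\end{equation}
The proofs use no other property of $\rho$.

\section{Adaptation and Coverage}\label{sec:theory}
Section \ref{ssec:model} fixes the data model and the assumptions. Section \ref{ssec:conv} proves adaptation, and Section \ref{ssec:cover} treats the regularity and credible sets. Section \ref{ssec:sharp} examines how far the rates and the assumptions are sharp.

\subsection{The Data Model}\label{ssec:model}
The data are given by \eqref{eq:data} with $u=\ud$ fixed. We write $\bbP_u,\E_u$ for the law of the data under $u$, and $\bbP^\dagger,\E^\dagger$ when $u=\ud$. The truth lies in a Besov ball
\[
\cB^\beta(R)=\Big\{u:\ \sum_{j\ge J}u_j^2\le R^2J^{-2\beta/d}\ \text{ for all }J\ge1\Big\},
\]
which contains the Sobolev ball $B_\beta(R)$. Both $\beta\in[\nu_-,\nu_+]$ and $R$ are unknown. The \emph{self-similar} class $\cS^\beta(R)$ consists of those $u\in\cB^\beta(R)$ with $\sum_{j\ge J}u_j^2\ge R^{-2}J^{-2\beta/d}$ for all $J$.

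Fix an even integer $s\ge\nu_++d/2$.

\begin{assumptions}\label{ass}
The map $G$ is defined on $\cH^r$, where $0\le r<\nu_-$. There is $a\ge0$ such that for every $R$ there are constants $c_R,C_R>0$ with the following properties.
\begin{enumerate}[(i)]
\item $\|G(u)-G(v)\|\le C_R\|u-v\|_{-a}$ for all $u,v\in B_r(R)$.
\item For each $K\ge C_R$ there is a subspace $V_K\subset\cH^s$, of finite dimension at least $c_RK^d$, on which $\|h\|_s\le C_RK^s\|h\|_0$, and such that
\[
\|G(u)-G(v)\|\ge c_RK^{-a}\|u-v\|_0\qquad\text{whenever }u,v\in B_r(R),\ u-v\in V_K .
\]
\item For some injective Hilbert--Schmidt operator $S$ on $Y$, one of the following holds.
\begin{enumerate}[(a)]
\item $W=0$, and there is $m>0$ with $\nu_->r+md/2$ such that, for all $v\in B_r(R)$ and \emph{all} $u\in\cH^r$,
\begin{equation}\label{eq:global}
\|S(G(u)-G(v))\|\ge c_R\Big(\frac{\min\{\|u-v\|_0,1\}}{1+\|u\|_r}\Big)^m .
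\end{equation}
\item $G$ is injective, $r<\alpha<\nu_-$, and $W(T)\ge\exp(1/\omega(T))$ for all large $T$, where
\[
\omega(T)=\inf\big\{\|S(G(u)-G(v))\|:\ u,v\in B_\alpha(T),\ \|u-v\|_r\ge1\big\}.
\]
\end{enumerate}
\end{enumerate}
\end{assumptions}

Conditions (i) and (ii) are local, and their constants may depend on $R$ in any way. The first says that $G$ smooths by $a$ derivatives. The second says that it smooths by no more than that in a fixed proportion of the directions at each frequency. It follows, with $V_K$ the range of $P_{\lceil K^d\rceil}$, from the two-sided estimate
\begin{equation}\label{eq:two}
c_R\|u-v\|_{-a}\le\|G(u)-G(v)\|\le C_R\|u-v\|_{-a},\qquad u,v\in B_r(R).
\end{equation}
Condition (iii) is global. In (a) the operator $S$ defines a norm in which the noise is finite, and the estimate is one-sided: only its dependence on $u$ must be polynomial.

\begin{remark}
Alternative (b) asks nothing of $G$ beyond injectivity. The ball $B_\alpha(T)$ is compact in $\cH^r$ and $G$ is continuous there, so $\omega(T)>0$ and a suitable $W$ exists. It may vanish on as large an interval $[0,T_0]$ as we please.
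\end{remark}

Define the effective dimension and the two rates by
\[
N=\big\lceil n^{d/(2\beta+2a+d)}\big\rceil,\qquad
\eps=N^{-\beta/d}\asymp\gamma^{\frac{2\beta}{2\beta+2a+d}},\qquad
\delta=N^{-(\beta+a)/d}\asymp\gamma^{\frac{2(\beta+a)}{2\beta+2a+d}} .
\]
Note that $n\delta^2\asymp N$. We measure regularity at resolution $J$ by the norm
\[
\tn{u}_J^2=J^{-2s/d}\|P_Ju\|_s^2+\|u-P_Ju\|_0^2 .
\]
From now on $\gamma$ is small, and constants $c,C$ do not depend on $\gamma$, $\theta$, $\beta$ or $\ud\in\cB^\beta(R)$.

\subsection{Convergence of the Posterior}\label{ssec:conv}

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass} hold, and let $\Pi$ be the hierarchical or the empirical Bayesian posterior. For each $R$ there is $M$ such that the set
\[
\mathcal A=\Big\{(u,\theta):\ \|G(u)-G(\ud)\|\le M\delta,\ \ \|u\|_r\le M,\ \ \tn{u}_N\le M\eps,\ \ \nu\ge\beta-\frac{M}{\log n}\Big\}
\]
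satisfies $\E^\dagger\Pi(\mathcal A\,|\,y)\to1$ as $\gamma\to0$, uniformly over $\beta\in[\nu_-,\nu_+]$ and $\ud\in\cB^\beta(R)$. If \eqref{eq:two} holds, then $\|u-\ud\|_0\le C\eps$ on $\mathcal A$.
\end{theorem}

\begin{remark}
When $\Theta$ is a single point and $W=0$, this is a contraction theorem for one fixed Gaussian prior, as in \cite{Stu}, at every truth at least as regular as its samples.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $e(u)=\|G(u)-G(\ud)\|$, and let
\[
\Lambda(u)=\frac{\dee\bbP_u}{\dee\bbP^\dagger}=\exp\Big(\sqrt n\,\la\eta,G(u)-G(\ud)\ra-\frac n2e(u)^2\Big),\qquad Z=\int\Lambda\,\dee\pi .
\]
We treat the hierarchical posterior $\Pi(E\,|\,y)=Z^{-1}\int_E\Lambda\,\dee\pi$ for any $\rho$ satisfying \eqref{eq:hyper}. Call a set $E$ \emph{negligible} if $\E^\dagger\Pi(E\,|\,y)\le Ce^{-cN}$. We show that $\mathcal A^c$ is negligible. As $N$ is at least a fixed power of $n$, the result for $\Pi_{\mathsf E}$ then follows from \eqref{eq:dom}.

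By Lemma \ref{lem:evidence} there is $C_0$ with $\bbP^\dagger(Z<e^{-C_0N})\le e^{-N}$. For any test $\psi$, that is, any function of $y$ with values in $\{0,1\}$, we have $\E^\dagger[(1-\psi)\Lambda(u)]=\E_u(1-\psi)$. Hence $E$ is negligible if some test satisfies
\begin{equation}\label{eq:crit}
\E^\dagger\psi\le Ce^{-N},\qquad \int_E\E_u(1-\psi)\,\pi(\dee u,\dee\theta)\le Ce^{-(C_0+1)N}.
\end{equation}
In upper bounds we may drop the factor $e^{-W}$ from $\pi$.

\emph{Step 1: distant states.} In case (iii)(a), fix $\alpha$ with $r+md/2<\alpha<\nu_-$. In both cases the truths are bounded in $\cH^\alpha$. Let $U=B_r(R_1)$, where $R_1$ exceeds $1+\|\ud\|_r$ for all of them, so that $\|u-\ud\|_r\ge1$ outside $U$. We show that $\{u\notin U\}$ is negligible.

For $t>0$ consider the test $\psi=1\{\|S(y-G(\ud))\|>t/2\}$. Its error probability under $\ud$, and under any $u$ with $\|S(G(u)-G(\ud))\|\ge t$, is at most
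\[
\bbP\big(\|S\eta\|\ge\sqrt n\,t/2\big)\le Ce^{-cnt^2}.
\]
It is therefore enough to find $t$ with $nt^2/N\to\infty$ such that the states outside $U$ with $\|S(G(u)-G(\ud))\|<t$ have $\pi$-measure at most $e^{-(C_0+1)N}$.

In case (a), Lemma \ref{lem:sieve} gives $M_1$ with $\mu_\theta(\|u\|_\alpha>M_1\sqrt N)\le e^{-(C_0+1)N}$. Suppose that $u\notin U$ and $\|u\|_\alpha\le M_1\sqrt N$, and put $w=u-\ud$. Interpolation gives $1\le\|w\|_r\le\|w\|_0^{1-r/\alpha}\|w\|_\alpha^{r/\alpha}$, so $\|w\|_0\ge cN^{-r/(2(\alpha-r))}$. By \eqref{eq:global} and $m/(\alpha-r)<2/d$,
\[
\|S(G(u)-G(\ud))\|\ge cN^{-m\alpha/(2(\alpha-r))}\ge cN^{-\alpha/d}=:t .
\]
Then $nt^2/N\ge cN^{2(\beta+a-\alpha)/d}\to\infty$.

In case (b) take $t=1/\log n$. Fix $T_0\ge\sup\|\ud\|_\alpha$ beyond which the lower bound on $W$ holds. For large $n$ we have $\omega(T_0)\ge t$. If $u\notin U$ and $\|S(G(u)-G(\ud))\|<t$, it follows that $\|u\|_\alpha>T_0$ and $\omega(\|u\|_\alpha)<t$. Thus $W(\|u\|_\alpha)\ge n$, and these states have $\pi$-measure at most $e^{-n}$.

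\emph{Step 2: priors that are too rough.} Let $N_\nu=n^{d/(2\nu+2a+d)}$. Lemma \ref{lem:rough} provides $c_1>0$ and tests $\psi_J$ with $\E^\dagger\psi_J\le e^{-J}$ and
\[
\int_U\E_u(1-\psi_J)\,\mu_\theta(\dee u)\le3e^{-c_1J}\qquad\text{whenever }J/2<N_\nu\le J .
\]
Let $\psi$ be the maximum of the $\psi_J$ over $J=2^iN$, $i\ge0$, and let $M_2=\max\{1,(C_0+1)/c_1\}$. Then \eqref{eq:crit} holds for $E=\{u\in U,\ N_\nu>M_2N\}$. Taking logarithms, $N_\nu\le M_2N$ implies $\nu\ge\beta-C/\log n$.

\emph{Step 3: the remaining priors.} If $\nu\ge\beta-C/\log n$ then $N^{-\nu/d}\le C\eps$. By Lemma \ref{lem:sieve}, for $M_3$ large enough,
\[
\mu_\theta(\tn{u}_N>M_3\eps)\le e^{-(C_0+1)N}.
\]
Apply Lemma \ref{lem:test} with $J=N$ and $x=M_3\delta$, so that $nx^2\ge cM_3^2N$. For large $M_3$ the resulting test satisfies \eqref{eq:crit} for the set $\{u\in U,\ \tn{u}_N\le M_3\eps,\ e(u)>C_1M_3\delta\}$. Together the three steps show that $\mathcal A^c$ is negligible for large $M$.

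Finally, if \eqref{eq:two} holds, then on $\mathcal A$
\[
\|u-\ud\|_0\le N^{a/d}\|u-\ud\|_{-a}+\|u-P_Nu\|_0+\|\ud-P_N\ud\|_0\le C\eps. \qedhere
\]
\end{proof}

\subsection{Recovery of the Regularity and Credible Sets}\label{ssec:cover}
Given any estimator $\hat u=\hat u(y)$, let $\hat\varrho$ be the smallest radius with $\Pi(\|u-\hat u\|_0\le\hat\varrho\,|\,y)\ge0.95$. Any other level in $(0,1)$ would serve equally well.

\begin{theorem}\label{thm:cover}
Let Assumptions \ref{ass} and \eqref{eq:two} hold, and let $\Pi$ be either posterior. For each $R$ there are $M$ and $L$ such that the following hold as $\gamma\to0$, uniformly over $\beta\in[\nu_-,\nu_+]$ and $\ud\in\cS^\beta(R)$.
\begin{enumerate}[(i)]
\item $\E^\dagger\Pi(|\nu-\beta|\le M/\log n\,|\,y)\to1$.
\item $\bbP^\dagger(\|\ud-\hat u\|_0\le L\hat\varrho)\to1$.
\item If $\hat u$ minimizes $\hat\varrho$ to within a factor of two, then $\bbP^\dagger(\hat\varrho\le M\eps)\to1$.
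\end{enumerate}
\end{theorem}

\begin{remark}
Some restriction on the truth is unavoidable for adaptive coverage, even in linear problems \cite{SVZ}. The present one includes the data model of \cite{DHS}. Indeed, if $\ud\sim\mu_{\theta^\dagger}$, then $\|\ud-P_J\ud\|_0$ has mean of order $J^{-\nu^\dagger/d}$ and Gaussian fluctuations smaller by a factor $J^{-1/2}$. By the Borel--Cantelli lemma, $\ud$ almost surely lies in $\cS^{\nu^\dagger}(R)$ for some $R$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
We keep the notation of the previous proof, and again it suffices to prove exponential bounds for the hierarchical posterior. Let $\|u-\ud\|_0\le C_2\eps$ on $\mathcal A$. This bound gives (iii) at once.

For (i), choose $t>0$ so small that $J=\lfloor tN\rfloor$ satisfies $R^{-1}(J+1)^{-\beta/d}\ge2C_2\eps$. By self-similarity, every $u$ occurring in $\mathcal A$ has
\[
\tn{u}_J\ge\|u-P_Ju\|_0\ge\tfrac12R^{-1}(J+1)^{-\beta/d}\ge cJ^{(\nu-\beta)/d}\,J^{-\nu/d}.
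\]
If $\nu>\beta+M'/\log n$, then $J^{(\nu-\beta)/d}\ge e^{cM'}$. For large $M'$, Lemma \ref{lem:sieve} bounds the $\mu_\theta$-measure of these states by $e^{-(C_0+1)N}$. So the complement of $\mathcal A'=\mathcal A\cap\{\nu\le\beta+M'/\log n\}$ is negligible, which proves (i).

For (ii) we show that the posterior cannot concentrate on a ball of radius $t\eps$ when $t$ is small. Let
\[
I=\int_{\mathcal A'}\int_{\mathcal A'}1\{\|u-u'\|_0\le2t\eps\}\,\Lambda(u)\Lambda(u')\,\pi(\dee u,\dee\theta)\,\pi(\dee u',\dee\theta').
\]
On $\mathcal A'\times\mathcal A'$ we have
\[
\E^\dagger[\Lambda(u)\Lambda(u')]=\exp\big(n\la G(u)-G(\ud),G(u')-G(\ud)\ra\big)\le e^{C_3N}.
\]
Fix an integer $k\ge C_3+2C_0+2$, and let $J=kN$ and $\nu\le\beta+M'/\log n$. In the standardized coordinates $(u_j/\sqrt{\tau_j(\theta)})_{j\le J}$, a ball of radius $2t\eps$ has diameter at most
\[
Ct\eps J^{1/2+\nu/d}\le Ctk^{\nu_+/d}\sqrt J .
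\]
This is at most $\sqrt J/5$ for small $t$, and then \eqref{eq:volume} bounds the $\mu_\theta$-measure of the ball by $e^{-J}$. Hence $\E^\dagger I\le e^{-(2C_0+2)N}$. Every ball $B$ of radius $t\eps$ satisfies
\[
\Pi(u\in B\,|\,y)\le\Pi(\mathcal A'^c\,|\,y)+\sqrt I/Z .
\]
The right side does not depend on $B$. After truncation at $1$, its expectation is at most $Ce^{-cN}$.

It follows that, with probability tending to one, $\hat\varrho\ge t\eps$ and the credible ball meets $\{\|u-\ud\|_0\le C_2\eps\}$. On that event $\|\hat u-\ud\|_0\le\hat\varrho+C_2\eps\le(1+C_2/t)\hat\varrho$.
\end{proof}

\subsection{Sharpness}\label{ssec:sharp}
We first record the standard argument that the rates cannot be improved, even when $\beta$ is known.

\begin{proposition}\label{prop:minimax}
Under Assumptions \ref{ass}(i),(ii), for each $R$ there is $c>0$ such that all estimators $\hat u$ and $\hat g$ satisfy
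\[
\sup_{u\in\cB^\beta(R)}\bbP_u(\|\hat u-u\|_0\ge c\eps)\ge\tfrac12,\qquad
\sup_{u\in\cB^\beta(R)}\bbP_u(\|\hat g-G(u)\|\ge c\delta)\ge\tfrac12 .
\]
\end{proposition}

\begin{proof}
Let $K=N^{1/d}$ and $k=\dim V_K\ge cN$. Let $V'$ be the subspace of $V_K$ orthogonal to the first $\lfloor k/2\rfloor$ basis vectors. On $V'$ we have $\|h\|_{-a}\le CK^{-a}\|h\|_0$ and, by interpolation, $\|h\|_\beta\le CK^\beta\|h\|_0$. For small $t$, the ball of radius $t\eps$ in $V'$ therefore lies in $B_\beta(R)$. It contains at least $2^{k/2}$ points at mutual distance at least $t\eps/2$. Their images under $G$ are at mutual distance between $ct\delta$ and $Ct\delta$, so the Kullback--Leibler divergences between the laws of the data are at most $Ct^2N$. For small $t$, Fano's lemma \cite[Ch.~2]{Tsy} gives both bounds.
\end{proof}

The next result shows that Assumption \ref{ass}(iii) cannot be dropped. It also shows that the threshold $\nu_->r+md/2$ is correct up to an additive constant that does not depend on $m$.

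\begin{proposition}\label{prop:fail}
Let $m\ge2$, $a\ge0$, $r=a+d$ and $W=0$. There is an injective map $G$ satisfying \eqref{eq:two} and \eqref{eq:global} with the following property. If $\nu_+<md/2-a-d/2$ and $\ud=0$, then both posteriors satisfy
\[
\E^\dagger\Pi(\|u\|_0\le R\,|\,y)\to0\qquad\text{for every }R .
\]
\end{proposition}

\begin{proof}
Let $Y=X\oplus\R$, $A\varphi_j=j^{-a/d}\varphi_j$ and $g(t)=(1+t^2)^{1+m/2}$. Define
\[
G(u)=\frac{1}{g(u_1)}\,(Au,\ u_1^2).
\]
Let $S$ multiply $\varphi_j$ by $1/j$ and fix $\R$,  so that $\|SAw\|=\|w\|_{-r}$. The components of $G(u)$ and $SG(u)$ along $\varphi_1$ and $\R$ form the point $\Gamma(u_1)$, where $\Gamma(t)=(t,t^2)/g(t)$. This curve is injective. Its derivative is proportional to $(g-tg',\,t(2g-tg'))$, which never vanishes. So $\Gamma$ is bi-Lipschitz on compact intervals. Since $Au$ is $g(u_1)$ times the first component of $G(u)$, estimate \eqref{eq:two} follows, even on balls of $\cH^0$.

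Now let $v\in B_r(R)$ and $u\in\cH^r$. If $|u_1|\le2R+1$, the same reasoning gives
\[
\|S(G(u)-G(v))\|\ge c\|u-v\|_{-r}\ge c\|u-v\|_0^2/\|u-v\|_r .
\]
If $|u_1|>2R+1$, the Lipschitz function $(x_1,x_2)\mapsto x_2-R|x_1|$ is nonpositive at $\Gamma(v_1)$ and at least $c|u_1|^{-m}$ at $\Gamma(u_1)$. In both cases \eqref{eq:global} holds.

Take $\ud=0$, so that $G(\ud)=0$. For a suitable constant $M$, the set $\{n^{1/(2m)}\le u_1\le n^{1/(2m)}+1,\ \|u-P_1u\|_0\le M\}$ has prior mass at least $\exp(-Cn^{1/m})$, and $\|G(u)\|\le C\gamma$ on it. By \eqref{eq:jensen},
\[
\bbP^\dagger\big(Z<\exp(-Cn^{1/m})\big)\le\exp(-n^{1/m}).
\]
Apply Lemma \ref{lem:rough} with $U=B_0(R)$, taking the maximum $\psi$ of the tests over all powers of two $J\ge N_{\nu_+}$. Then $\E^\dagger\psi$ and $\E^\dagger[(1-\psi)\int_{u\in U}\Lambda\,\dee\pi]$ are both at most $C\exp(-cN_{\nu_+})$. The hypothesis on $\nu_+$ says that $N_{\nu_+}/n^{1/m}\to\infty$. Hence $\E^\dagger\Pi(u\in U\,|\,y)\le C\exp(-n^{1/m})$, and \eqref{eq:dom} extends the conclusion to $\Pi_{\mathsf E}$.
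\end{proof}

\section{Examples}\label{sec:ex}
We now verify the assumptions for three PDE models. Let $D\subset\R^d$, $d\le3$, be a smooth bounded domain.

\emph{Darcy flow.} Here $G(u)=p\in L^2(D)$, where
\[
-\nabla\cdot(e^u\nabla p)=f\ \text{ in }D,\qquad p=0\ \text{ on }\partial D,
\]
and $f$ is smooth and positive on $\overline D$. The basis is that of the Neumann Laplacian.

\emph{The Schr\"odinger equation.} Here $G(u)=p\in L^2(D)$, where
\[
-\Delta p+e^up=0\ \text{ in }D,\qquad p=g\ \text{ on }\partial D,
\]
and $g$ is smooth and positive. The basis is that of the Dirichlet Laplacian.

\emph{Navier--Stokes.} Here $d=2$, and $X$ is the space of divergence-free, mean-zero vector fields on the torus $\mathbb T^2$, with the eigenbasis of the Stokes operator $\mathsf A$. The value $G(u)=p\in L^2((0,1)\times\mathbb T^2)^2$ is the velocity solving
\[
\partial_tp+\mathsf Ap+\mathsf P\,\nabla\cdot(p\otimes p)=f,\qquad p(0)=u,
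\]
where $\mathsf P$ is the Leray projector and $f\in X$ is smooth. The unit viscosity is only for brevity.

In the first two examples the classes $\cB^\beta(R)$ carry the boundary conditions of the basis. Up to a change of radius, they contain the $H^\beta$ balls of functions supported in a fixed compact subset of $D$.

\begin{theorem}\label{thm:ex}
Assumptions \ref{ass} hold for the three problems under the following conditions.
\begin{center}
\begin{tabular}{lccc}
\hline
 & $a$ & Gaussian prior, $W=0$ & suitable $W$\\
\hline
Darcy flow & $1$ & $\nu_->4+3d+d^2/4$ & $\nu_->1+d/2$\\
Schr\"odinger & $2$ & $\nu_->4+3d+d^2/4$ & $\nu_->2+d/2$\\
Navier--Stokes & $1$ & $\nu_->23/2$ & $\nu_->2$\\
\hline
\end{tabular}
\end{center}
The last two problems satisfy \eqref{eq:two}, so all conclusions of Theorems \ref{thm:main} and \ref{thm:cover} apply to them. For Darcy flow, the set $\mathcal A$ of Theorem \ref{thm:main} is contained in
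\begin{equation}\label{eq:darcyrate}
\big\{\|u-\ud\|_{L^2}\le C\gamma^{2(\beta-1)/(2\beta+2+d)}\big\}.
\end{equation}
\end{theorem}

The rate \eqref{eq:darcyrate} is the one obtained in \cite{NVW} by penalized least squares with $\beta$ known. We do not claim that it is minimax.

The proof occupies the next three subsections. In each we write
\[
p=G(u),\qquad q=G(v),\qquad z=p-q,\qquad w=u-v,\qquad T=1+\|u\|_r .
\]
We define $S$ by $\|Sz\|=\sup\{\la z,\phi\ra:\|\phi\|_{H^2}\le1\}$. It is Hilbert--Schmidt because the observation domain has dimension at most three. We use standard Schauder and $H^2$ estimates and the maximum principle \cite{GT}. In the elliptic examples $\cH^t$ embeds in $H^t(D)$ for $t\ge0$.

\subsection{Darcy Flow}
\emph{Local estimates.} Let $r>1+d/2$ and $u,v\in B_r(R)$. Then $u,v$ are bounded in a H\"older space $C^{1,\vartheta}(\overline D)$, and $p,q$ in $C^{2,\vartheta}(\overline D)$. Write $e^u-e^v=bw$ with $b=\int_0^1e^{v+tw}\dee t$, which is bounded in $C^1$ and bounded below. We have $-\nabla\cdot(e^u\nabla z)=\nabla\cdot(bw\nabla q)$. The operator $-\nabla\cdot(e^u\nabla\,\cdot\,)$ is an isomorphism from $H^2\cap H^1_0$ to $L^2$, so by duality
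\begin{equation}\label{eq:dual}
\|z\|\asymp\sup\Big\{\int_Dbw\,\nabla q\cdot\nabla\phi:\ \phi\in H^2\cap H_0^1,\ \|\phi\|_{H^2}\le1\Big\}.
\end{equation}
Since $b\nabla q\cdot\nabla\phi$ is bounded in $H^1=\cH^1$, condition (i) holds with $a=1$.

By Hopf's lemma $\nabla q\ne0$ on $\partial D$. The ball $B_r(R)$ is compact in $C^{1,\vartheta}$ for small $\vartheta$, so there is a ball $B\subset D$, near the boundary, on which $|\nabla q|\ge c$ for all $v\in B_r(R)$. Fix a nonzero smooth radial bump function $\zeta$. Let $V_K$ be spanned by at least $cK^d$ functions $\zeta_i=\zeta(K(\cdot-x_i))$ with disjoint supports in $B$. Then $\|h\|_s\le CK^s\|h\|_0$ on $V_K$. For $w=\sum_ic_i\zeta_i$ take $\phi=-\sum_ic_i\nabla q(x_i)\cdot\nabla\zeta_i$. Freezing the Lipschitz coefficient $b\nabla q$ at $x_i$ and integrating by parts gives
\[
\int_Dbw\,\nabla q\cdot\nabla\phi=\sum_ic_i^2\Big(b(x_i)\|\nabla q(x_i)\cdot\nabla\zeta_i\|_{L^2}^2+O(K)\|\zeta_i\|_{L^2}^2\Big)\ge cK^2\|w\|_0^2
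\]
for large $K$. As $\|\phi\|_{H^2}\le CK^3\|w\|_0$, condition (ii) follows from \eqref{eq:dual}.

Next let $h=1-e^{v-u}$, which satisfies $-\nabla\cdot(he^u\nabla p)=\nabla\cdot(e^v\nabla z)$. Multiplying by $h$ and integrating,
\[
\frac12\int_Dfh^2-\frac12\int_{\partial D}h^2e^u\,\partial_{\mathsf n}p=\int_Dh\,\nabla\cdot(e^v\nabla z).
\]
The outward normal derivative of $p$ is nonpositive, so
\begin{equation}\label{eq:H2}
\|u-v\|_0\le C\|G(u)-G(v)\|_{H^2}.
\end{equation}
In particular $G$ is injective, and the last column of the table follows.

\emph{The global estimate.} Let $r>4+d/2$, let $v\in B_r(R)$, and let $u\in\cH^r$ be arbitrary. Then $\|u\|_{C^4}\le CT$. Dividing each equation by its own conductivity and subtracting gives
\begin{equation}\label{eq:nondiv}
-\Delta z-\nabla u\cdot\nabla z=f\,(e^{-u}-e^{-v})+\nabla w\cdot\nabla q .
\end{equation}
The left side involves $u$ only through its gradient, and this is the source of the polynomial bound.

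Assume $w\ne0$. Let $|w|$ attain its maximum over $\overline D$ at $x_0$, and put $\xi=\min\{\|w\|_\infty,1\}$. We have $\nabla w(x_0)=0$; if $x_0\in\partial D$ this uses the Neumann condition. Let $t=c_0\xi/T$ with $c_0$ small. Choose a smooth $\phi\ge0$ of integral one, compactly supported in $D\cap\{|x-x_0|<t\}$, with
\begin{equation}\label{eq:bump}
\|\phi\|_{H^k}\le Ct^{-k-d/2},\qquad 0\le k\le4 .
\end{equation}
On the support of $\phi$, the function $w$ has one sign, $|w|\ge\xi/2$ and $|\nabla w|\le CTt=Cc_0\xi$. There $f(e^{-u}-e^{-v})=fe^{-v}(e^{-w}-1)$ has one sign and modulus at least $c\xi$, with $c$ independent of $c_0$. Also $|\nabla q|\le C$, because $q$ depends only on $v$. For small $c_0$, testing \eqref{eq:nondiv} against $\phi$ therefore gives
\[
c\xi\le\big|\la z,-\Delta\phi+\nabla\cdot(\phi\nabla u)\ra\big|\le C\|Sz\|\big(t^{-4-d/2}+Tt^{-3-d/2}\big)\le C\|Sz\|\,t^{-4-d/2}.
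\]
Hence $\|Sz\|\ge c(\xi/T)^{5+d/2}$. Since $\xi\ge c\min\{\|w\|_0,1\}$, this is \eqref{eq:global} with $m=5+d/2$. For $r$ close to $4+d/2$, the requirement $\nu_->r+md/2$ is the one in the table.

\emph{The rate for the state.} For smooth $v\in B_r(M)$, apply elliptic regularity and the Moser product and composition estimates \cite[Ch.~13]{Tay} to $-\Delta q=\nabla v\cdot\nabla q+fe^{-v}$. Since $v$, $\nabla v$ and $\nabla q$ are uniformly bounded, this gives $\|q\|_{H^{s+1}}\le C(1+\|v\|_s+\|q\|_{H^s})$. The last term can be absorbed by interpolation, so
\[
\|G(v)\|_{H^{s+1}}\le C(1+\|v\|_s).
\]
Let $K=N^{1/d}$ and $(u,\theta)\in\mathcal A$. Both $P_Nu$ and $P_N\ud$ are bounded in $\cH^r$ and have $\cH^s$ norm at most $CK^{s-\beta}$. By (i), $\|G(P_Nu)-G(P_N\ud)\|\le CK^{-\beta-1}$. Then \eqref{eq:H2} and interpolation between $L^2$ and $H^{s+1}$ give
\[
\|P_Nu-P_N\ud\|_0\le C\big(K^{-\beta-1}\big)^{\frac{s-1}{s+1}}\big(K^{s-\beta}\big)^{\frac{2}{s+1}}=CK^{1-\beta}.
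\]
The two tails are at most $CK^{-\beta}$, and \eqref{eq:darcyrate} follows. \qed

\subsection{The Schr\"odinger Equation}
The difference $z$ vanishes on $\partial D$ and satisfies
\begin{equation}\label{eq:schr}
-\Delta z+e^uz=-(e^u-e^v)\,q .
\end{equation}

\emph{Local estimates.} Let $r>2+d/2$ and $u,v\in B_r(R)$. By the maximum principle $q\ge c>0$. The right side of \eqref{eq:schr} is $-bw$, where $b=q\int_0^1e^{v+tw}\dee t$, and both $b$ and $1/b$ are bounded in $C^2$. Multiplication by $b$ is thus an isomorphism of $\cH^2=H^2\cap H^1_0$, and $-\Delta+e^u$ is an isomorphism from $\cH^2$ to $L^2$. By duality $\|z\|\asymp\|bw\|_{-2}\asymp\|w\|_{-2}$. This is \eqref{eq:two} with $a=2$, and it implies injectivity.

\emph{The global estimate.} Let $r>4+d/2$, $v\in B_r(R)$ and $u\in\cH^r$. Define $x_0$, $\xi$, $t$ and $\phi$ as for Darcy flow. Again $w$ has one sign and $|w|\ge\xi/2$ on the support of $\phi$. Let $\chi=1/(1+e^u)$, whose derivatives of order $k\le4$ are bounded by $CT^k$. Testing \eqref{eq:schr} against $\chi\phi$ gives
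\[
\la z,-\Delta(\chi\phi)+(1-\chi)\phi\ra=-\int_D\frac{e^u-e^v}{1+e^u}\,q\,\phi .
\]
If $w\ge\xi/2$, then $u$ is bounded below and the fraction equals $(1-e^{-w})e^u/(1+e^u)\ge c\xi$. If $w\le-\xi/2$, then $u$ is bounded above and the fraction equals $-e^v(1-e^w)/(1+e^u)\le-c\xi$. By \eqref{eq:bump} and $T\le1/t$, the left side is at most $C\|Sz\|t^{-4-d/2}$ in modulus. So \eqref{eq:global} holds with $m=5+d/2$. \qed

\subsection{The Navier--Stokes Equations}
\emph{Local estimates.} Let $r=2$ and $u,v\in B_2(R)$. The solutions are bounded in $H^2$ on $[0,1]$, and hence uniformly bounded \cite{CF}. Write $|z|_{-1}=\|\mathsf A^{-1/2}z\|_0\asymp\|z\|_{-1}$. Pairing the equation for $z$ with $\mathsf A^{-1}z$ gives
\[
\Big|\frac12\frac{\dee}{\dee t}|z|_{-1}^2+\|z\|_0^2\Big|\le C\|z\otimes p+q\otimes z\|_{L^2}\,|z|_{-1}\le C\|z\|_0\,|z|_{-1}.
\]
Gronwall's inequality yields $\int_0^1\|z\|_0^2\,\dee t\le C|w|_{-1}^2$. The same estimate gives $\frac{\dee}{\dee t}|z|_{-1}^2\ge-C\|z\|_0^2$. Hence $|w|_{-1}^2\le|z(t)|_{-1}^2+C\int_0^1\|z\|_0^2$ for every $t$, and integrating in $t$ gives the reverse inequality. This is \eqref{eq:two} with $a=1$.

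\emph{The global estimate.} Let $r=3$, $v\in B_3(R)$, $u\in\cH^3$ and $\xi=\min\{\|w\|_0,1\}$. The energy inequality gives $\|p\|_0\le CT$ on $[0,1]$. If $\|\phi\|_3\le1$, then $\nabla\phi$ is bounded, and the weak form of the equation shows that $\la z,\phi\ra$ is Lipschitz in time with constant $CT^2$. For $t\le1$, average over time against a smooth probability density supported in $(0,t)$, with $H^2$ norm at most $Ct^{-5/2}$. Taking the supremum over $\phi$, we get
\[
\|w\|_{-3}\le Ct^{-5/2}\|Sz\|+CT^2t .
\]
On the other hand $\|w\|_{-3}\ge\|w\|_0^2/\|w\|_3\ge c\xi^2/T$. Choosing $t=c_0\xi^2/T^3$ with $c_0$ small gives $\|Sz\|\ge c\xi^7T^{-17/2}$. So \eqref{eq:global} holds with $m=17/2$, and $r+md/2=23/2$. This completes the proof of Theorem \ref{thm:ex}. \qed

\section{Conclusions}\label{sec:C}
Learning the regularity of a Gaussian prior gives adaptive inference in nonlinear inverse problems, as it does in linear ones, provided that distant states cannot imitate the data too well. For the three PDE models studied here the equation itself rules out such states, and the prior need not be rescaled. For general locally stable maps they can make the posterior inconsistent, and a fixed change to the tails of the prior repairs this.

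Several limitations remain. The smoothness thresholds for $W=0$ in Theorem \ref{thm:ex} are high. Proposition \ref{prop:fail} shows that the general threshold is nearly sharp, but the exponents $m$ found for the examples are probably not. Theorem \ref{thm:cover} does not cover Darcy flow, and its inflation factor depends on $R$. The empirical Bayesian estimate is taken over a grid, and the noise is white. Finally, we do not know whether an estimate like \eqref{eq:global} holds for problems with boundary data, such as the non-Abelian X-ray transform of \cite{MNP}.

\appendix
\section{Supporting Lemmas}
We use three classical facts about a centred Gaussian measure $\mu$ on a Hilbert space \cite{Bog}.
\begin{itemize}
\item \emph{Concentration.} If the covariance has trace at most $A^2$ and norm at most $\sigma_*^2$, then $\mu(\|u\|>A+t)\le e^{-t^2/(2\sigma_*^2)}$.
\item \emph{Anderson's inequality.} If $V$ is a symmetric convex Borel set, then $\mu(h+V)\le\mu(V)$ for every $h$.
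\item \emph{The Cameron--Martin bound.} For such $V$, $\mu(h+V)\ge e^{-|h|^2/2}\mu(V)$, where $|h|$ is the Cameron--Martin norm.
\end{itemize}
By \eqref{eq:eig}, the Cameron--Martin norm of $\mu_\theta$ is equivalent to $\|\cdot\|_{\nu+d/2}$, uniformly in $\theta$.

A ball of radius $x$ in $\R^k$ has volume at most $(2\pi e/k)^{k/2}x^k$. So the standard Gaussian measure of a set $E\subset\R^k$ satisfies
\begin{equation}\label{eq:volume}
N(0,I_k)(E)\le(e/25)^{k/2}\le e^{-k}\qquad\text{if }\operatorname{diam}E\le\sqrt k/5 .
\end{equation}
The notation $e(u)$, $\Lambda$, $Z$ and $N_\nu$ below is that of the proof of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:sieve}
Let $\alpha<\nu_-$. There are $c,C,M_0>0$ such that, for all $\theta\in\Theta$, $J\ge1$ and $M\ge M_0$,
\[
\mu_\theta(\|u\|_\alpha>M)\le e^{-cM^2},\qquad \mu_\theta\big(\tn{u}_J>MJ^{-\nu/d}\big)\le e^{-cM^2J}.
\]
The set $\{\tn{u}_J\le1\}$ can be covered by $e^{CJ}$ Borel sets of $\|\cdot\|_{-a}$-diameter at most $4J^{-a/d}$.
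\end{lemma}

\begin{proof}
In $\cH^\alpha$ the covariance has uniformly bounded trace. In the norm $\tn{\cdot}_J$ its eigenvalues are $(j/J)^{2s/d}\tau_j(\theta)$ for $j\le J$ and $\tau_j(\theta)$ for $j>J$. Since $s\ge\nu+d/2$, each is at most $CJ^{-1-2\nu/d}$, and their sum is at most $CJ^{-2\nu/d}$. Both tail bounds follow by concentration.

If $\tn{u}_J\le1$ then $\|u-P_Ju\|_{-a}\le J^{-a/d}$. In the norm $\|\cdot\|_{-a}$, the projection $P_Ju$ lies in a $J$-dimensional ellipsoid with semi-axes $(J/j)^{(s+a)/d}J^{-a/d}$. This ellipsoid contains the ball of radius $J^{-a/d}$. By comparing volumes, it is covered by at most $3^J(J^J/J!)^{(s+a)/d}\le e^{CJ}$ balls of that radius.
\end{proof}

\begin{lemma}\label{lem:evidence}
Let Assumption \ref{ass}(i) and \eqref{eq:hyper} hold, with $r<\alpha<\nu_-$. There is $C_0$ such that $\bbP^\dagger(Z<e^{-C_0N})\le e^{-N}$ for all $\beta\in[\nu_-,\nu_+]$ and $\ud\in\cB^\beta(R)$.
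\end{lemma}

\begin{proof}
First let $E$ be any set of positive $\pi$-measure on which $ne(u)^2\le x$. Let $\bar g$ be the $\pi$-average of $G(u)-G(\ud)$ over $E$. Jensen's inequality gives $\log(Z/\pi(E))\ge-x/2+\sqrt n\la\eta,\bar g\ra$, and $n\|\bar g\|^2\le x$. Hence, for $t>0$,
\begin{equation}\label{eq:jensen}
\bbP^\dagger\Big(Z<\pi(E)\,e^{-x/2-\sqrt{2xt}}\Big)\le e^{-t}.
\end{equation}

Now let $|\nu-\beta|\le1/\log n$, so that $j^{|\nu-\beta|}\le C$ for $j\le N$. By Lemma \ref{lem:sieve}, for a large constant $M$ the set $\{\|u\|_\alpha\le M,\ \tn{u}_N\le M\eps\}$ has $\mu_\theta$-measure at least $1/2$. By the same lemma it is a union of $e^{CN}$ pieces, each contained in a translate of
\[
V=\{\|u\|_\alpha\le2M,\ \|u\|_{-a}\le4M\delta\}.
\]
Anderson's inequality gives $\mu_\theta(V)\ge e^{-CN}$.

Let $h=P_N\ud$. Summing over dyadic blocks gives $\|h\|_{\nu+d/2}^2\le CN$, so $\mu_\theta(h+V)\ge e^{-CN}$. On $h+V$ the norm $\|u\|_\alpha$ is bounded, and so is $W(\|u\|_\alpha)$. Also $\|u-\ud\|_{-a}\le C\delta$ there, and thus $ne(u)^2\le CN$. By \eqref{eq:hyper}, the set $E=(h+V)\times\{|\nu-\beta|\le1/\log n\}$ has $\pi(E)\ge e^{-CN}$. Apply \eqref{eq:jensen} with $x=CN$ and $t=N$.
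\end{proof}

In the last two lemmas $U$ is a ball containing $\ud$ on which Assumptions \ref{ass}(i),(ii) hold.

\begin{lemma}\label{lem:test}
There are $C_1$ and $M_0$ such that, for all $J\ge1$ and $x\ge M_0\gamma\sqrt J$, some test $\psi$ satisfies $\E^\dagger\psi\le e^{-nx^2}$ and
\[
\E_u(1-\psi)\le e^{-nx^2}\qquad\text{whenever }u\in U,\ \ \tn{u}_J\le xJ^{a/d},\ \ e(u)>C_1x .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sieve} and condition (i), the set $\{u\in U:\tn{u}_J\le xJ^{a/d}\}$ splits into $e^{CJ}$ pieces whose images under $G$ have diameter at most $C_1x/4$, for some $C_1\ge8$. From each piece that contains a point $u^{(i)}$ with $e(u^{(i)})>C_1x$, choose one such point. Put $g_i=G(u^{(i)})-G(\ud)$, and let $\psi=1$ if
\[
\la y-G(\ud),g_i\ra>\tfrac12\|g_i\|^2\qquad\text{for some }i .
\]
The left side is Gaussian with variance $\|g_i\|^2/n$. Its mean is zero under $\ud$, and at least $\frac34\|g_i\|^2$ under any $u$ in the $i$th piece. So $\E^\dagger\psi\le e^{CJ-8nx^2}$ and $\E_u(1-\psi)\le e^{-2nx^2}$. The claim follows for large $M_0$.
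\end{proof}

\begin{lemma}\label{lem:rough}
There is $c_1>0$ such that for all sufficiently large $J$ some test $\psi_J$ satisfies $\E^\dagger\psi_J\le e^{-J}$ and
\[
\int_U\E_u(1-\psi_J)\,\mu_\theta(\dee u)\le3e^{-c_1J}\qquad\text{whenever }J/2<N_\nu\le J .
\]
\end{lemma}

\begin{proof}
Let $M_0\ge1$ be large enough for Lemmas \ref{lem:sieve} and \ref{lem:test}. Let $\psi_J$ be the test of Lemma \ref{lem:test} with $x=M_0\gamma\sqrt J$. The condition on $N_\nu$ implies
\begin{equation}\label{eq:balance}
1\le\gamma J^{1/2+(\nu+a)/d}\le C .
\end{equation}
The lower bound gives $xJ^{a/d}\ge M_0J^{-\nu/d}$, so $\mu_\theta(\tn{u}_J>xJ^{a/d})\le e^{-cJ}$ by Lemma \ref{lem:sieve}. In view of Lemma \ref{lem:test}, it remains to show that
\[
E=\{u\in U:\ e(u)\le C_1x\}
\]
has $\mu_\theta$-measure at most $e^{-cJ}$.

Let $K=tJ^{1/d}$, with a small constant $t$ to be chosen, and let $k=\dim V_K\ge ct^dJ$. Under $\mu_\theta$ we can write $u=u'+h$, where $h$ is independent of $u'$ and is a standard Gaussian vector in $V_K$ for the Cameron--Martin norm. Fix $u'$. By condition (ii), the set $\{h\in V_K:u'+h\in E\}$ has $\|\cdot\|_0$-diameter at most $CK^ax$. By interpolation, $\|h\|_{\nu+d/2}\le CK^{\nu+d/2}\|h\|_0$ on $V_K$. Using \eqref{eq:balance}, the Cameron--Martin diameter of this set is therefore at most
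\[
CK^{\nu+a+d/2}\,\gamma\sqrt J\le Ct^{\nu+a+d/2}\sqrt J\le Ct^{\nu_-}\sqrt k .
\]
Choose $t$ so that the right side is at most $\sqrt k/5$. Then \eqref{eq:volume} bounds the conditional probability of $E$ given $u'$ by $e^{-k}\le e^{-cJ}$, and integrating over $u'$ completes the proof.
\end{proof}

\end{document}
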